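\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Nst}{N^{\mathrm{st}}}
\newcommand{\Nsep}{N^{\mathrm{sep}}}

\begin{document}

\title{Configuration Spaces and the Asymptotics of Stably Regular Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
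\maketitle

\begin{abstract}\noindent
Borsuk's problem asks for the least $N$ such that some map $\RR^d\to\RR^N$ is $k$-regular, that is, sends any $k$ distinct points to linearly independent vectors. General position gives $N\le (d+1)k$, while the equivariant topology of the configuration space $F(\RR^d,k)$ cannot force $N$ above $dk$.
We solve the problem asymptotically, in every fixed dimension, for smooth maps that remain $k$-regular under small perturbations. The answer is $(1+o(1))\min\{d+1,2^{d-1}\}\,k$. So for $d\ge3$ general position is asymptotically optimal, and the equivariant obstruction is incomplete. The same holds for holomorphic maps, and hence the formula conjectured by Buczy\'nski, Januszkiewicz, Jelisiejew \& Micha{\l}ek fails for stable holomorphic maps. In contrast, $dk$ dimensions suffice for points that keep any prescribed distance from each other.

The proof constructs zeros of the test map at which it is a submersion. This also shows, over $\RR$ and over $\CC$, that
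(1) in any fixed number $\ge4$ of variables the maximal Waring rank is asymptotic to the generic rank, and
(2) the maximal rank of an $n\times n\times n$ tensor is asymptotic to $n^2/3$.
\end{abstract}

%=====================================================================
\section{Introduction and statement of main results}
%=====================================================================

\subsection{Configuration spaces and $k$-regular maps}

We write $F(X,k)$ for the space of $k$-tuples of pairwise distinct points in $X$, with its action of the symmetric group $\Sym_k$. Let $\KK$ be $\RR$ or $\CC$. A continuous map $f\colon X\to\KK^N$ is \emph{$k$-regular} if $f(x_1),\dots,f(x_k)$ are linearly independent for every $(x_1,\dots,x_k)\in F(X,k)$. Equivalently, linear combinations of the components of $f$ interpolate arbitrary values at any $k$ nodes. Borsuk's problem \cite{Borsuk} is to find the least $N=N(d,k)$ for which a $k$-regular map $\RR^d\to\RR^N$ exists.

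This problem is one of the main applications of the equivariant topology of configuration spaces \cite{CH,Chisholm,BLZ,BLZ2,Book}. A $k$-regular map induces an $\Sym_k$-equivariant map
\begin{equation}\label{eq:test}
F(\RR^d,k)\longrightarrow V_k(\RR^N)
\end{equation}
to the Stiefel manifold of $k$-frames, and obstructions to \eqref{eq:test} bound $N(d,k)$ from below. These obstructions vanish for $N\ge d(k-1)+1$. On the other side, general position gives $N(d,k)\le(d+1)k$. For fixed $d$ the basic question is therefore whether the answer grows like $dk$ or like $(d+1)k$. In the dimensions $d=1,2,4$, where the growth rate is known, it is $dk$.

\subsection{Stably $k$-regular maps}

Let $D$ be the closed unit ball in $\KK^d$. We call a map $D\to\KK^N$ \emph{admissible} if it is smooth (for $\KK=\RR$), or holomorphic in a neighborhood of $D$ (for $\KK=\CC$).

\begin{definition}
An admissible map is \emph{stably $k$-regular} if all admissible maps in some $C^\infty$-neighborhood of it are $k$-regular. We denote by $\Nst_\KK(d,k)$ the least $N$ for which a stably $k$-regular map $D\to\KK^N$ exists.
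\end{definition}

Stability controls what happens when points collide, in the way the immersion condition does for injective maps. It holds whenever the interpolants of a smooth function stay bounded as the nodes collide (Remark~\ref{rem:bounded}). It also holds for the maps of Buczy\'nski, Januszkiewicz, Jelisiejew \& Micha{\l}ek \cite{BJJM} that give the best known general upper bound for $N(d,k)$. Throughout the paper we put
\[
\kappa(d):=\min\{d+1,\,2^{d-1}\},
\]
so that $\kappa(1)=1$, $\kappa(2)=2$, and $\kappa(d)=d+1$ for $d\ge3$.

\begin{theorem}\label{th:main}
For every $d\ge1$ there is a constant $C_d$ such that, for $\KK=\RR$ and $\KK=\CC$ and all $k\ge1$,
\[
\kappa(d)\,k-C_d\,k^{1-\frac1{3d}}\ \le\ \Nst_\KK(d,k)\ \le\ \kappa(d)\,k .
\]
\end{theorem}

The new part is the lower bound for $d\ge3$. It lies $k-o(k)$ beyond anything that \eqref{eq:test} can detect. Instead of an obstruction class we use a single zero of the test map
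\[
F(\RR^d,k)\times\RR^k\longrightarrow\RR^N,\qquad (x,a)\longmapsto \textstyle\sum_i a_if(x_i),
\]
at which this map is a submersion. We call such a zero a \emph{transversal relation}. The proof has three steps:
\begin{compactitem}
\item a construction of short transversal relations for trigonometric polynomials, in Sections~\ref{sec:translates} and~\ref{sec:torus};
\item a gluing of these relations to one for all polynomials of bounded degree, in Section~\ref{sec:poly};
\item a rescaling argument that transports the result to generic smooth maps, in Section~\ref{sec:stable}.
\end{compactitem}

\subsection{Further results}

Along the way we obtain:
\begin{compactenum}[\rm (1)]
\item transversal relations of asymptotically minimal length for polynomials in $d\ge3$ variables, in Theorem~\ref{th:poly};
\item a criterion that rules out $k$-regularity of an individual smooth map, with no stability assumption, in Theorem~\ref{th:osc};
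\item for every $\delta>0$, a map $[0,1]^d\to\RR^{dk}$ that is $k$-regular on all tuples with pairwise distances at least $\delta$, in Theorem~\ref{th:sep}.
\end{compactenum}
Let $\Nsep(d,k)$ be the least target dimension in which maps as in (3) exist for every $\delta>0$. Then $\Nsep(d,k)\le N(d,k)\le\Nst_\RR(d,k)$. For $d$ a power of $2$ the limits as $k\to\infty$ are now as follows.
\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
 & $\Nsep(d,k)/k$ & $N(d,k)/k$ & $\Nst_\RR(d,k)/k$\\ \hline
$d=1,2$ & $d$ & $d$ & $d$\\ \hline
$d=4$ & $4$ & $4$ & $5$\\ \hline
$d=8,16,\dots$ & $d$ & unknown & $d+1$\\ \hline
\end{tabular}
\end{center}
We do not determine the growth of $N(d,k)$ itself, where all continuous maps are allowed. The row $d=4$ shows that stability cannot simply be dropped from Theorem~\ref{th:main}.

\subsection{Applications}

In Section~\ref{sec:app} we treat the following questions.
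\begin{compactitem}
\item It is conjectured in \cite{BJJM} that a continuous $k$-regular map $\CC^d\to\CC^N$ exists if and only if $N\ge d(k-1)+1$. For $d\ge3$ and large $k$ we show that no stable holomorphic map attains this value, so the Hilbert scheme method that suggested the conjecture cannot prove it.
\item For every compact manifold of dimension $d\ge3$ the least target dimension of a stably $k$-regular map is $(d+1)k-o(k)$.
\item The maximal Waring rank of forms of degree $e$ in $d+1\ge4$ variables is $(1+o(1))\frac1{d+1}\binom{e+d}{d}$ as $e\to\infty$.
\item The maximal rank of an $n\times n\times n$ tensor is $n^2/3+O(n^{9/5})$.
\end{compactitem}

\subsection{Connections with earlier results}

\subsubsection{Lower bounds}

Let $\alpha(k)$ be the number of ones in the binary expansion of $k$. F.~Cohen \& Handel \cite{CH} for $d=2$, and Chisholm \cite{Chisholm} for all powers $d$ of $2$, proved that
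\begin{equation}\label{eq:chisholm}
\text{an equivariant map \eqref{eq:test} exists only if }\ N\ge d(k-\alpha(k))+\alpha(k).
\end{equation}
Building on their study of the Fadell--Husseini index \cite{BLZ}, Blagojevi\'c, L\"uck \& Ziegler \cite{BLZ2} stated this for all $d$. That proof relied on an incorrect result from the literature, and corrected bounds, some of them weaker, are given in \cite{Book}. For $k$ prime, a $k$-regular map $\CC^d\to\CC^N$ requires $N\ge d(k-1)+1$ by \cite{BCLZ}. None of these bounds exceeds $dk$. Stability under perturbation was considered, for neighborly submanifolds, by Vassiliev \cite{Vassiliev}.

\subsubsection{Constructions}

In \cite{BJJM} $k$-regular maps $\KK^d\to\KK^N$ are constructed with $N=(d+1)(k-1)$ in general, and with $N=d(k-1)+1$ if $d\le2$ or $k\le9$. The method was taken further by Jelisiejew \& Keneshlou \cite{JK}. The upper bound in Theorem~\ref{th:main} is the construction of \cite{BJJM}; we only add the proof of stability. For $\KK=\CC$ and $d=3$ the constant $4$ can be anticipated from Iarrobino's large families of Gorenstein algebras \cite{Iarrobino}, since Gorenstein schemes in $\CC^3$ are smoothable.

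\subsubsection{Ranks and secant varieties}

The Alexander--Hirschowitz theorem \cite{AH} says for which $k$ the test map of the Veronese embedding is a submersion at a \emph{generic} point. We need it to be a submersion at a \emph{zero}. Blekherman \& Teitler \cite{BT} showed that the maximal rank is at most twice the generic rank. In our language, their argument uses a generic decomposition minus itself as the zero. To our knowledge this factor $2$ was the best asymptotic bound for forms in four or more variables. For complex ternary forms the maximal rank is $e^2/4+O(e)$ by De~Paris \cite{DeParis}. For complex $n\times n\times n$ tensors the best asymptotic bound we know is $(\frac12+o(1))n^2$, due to Atkinson \& Stephens \cite{AS}.

We borrow two tools. The gluing in Section~\ref{sec:rel} is a toric degeneration in the style of Viro's patchworking, of the kind used for secant dimensions by Draisma \cite{Draisma}. Theorem~\ref{th:translates} is the stationarity argument of Blomenhofer \& Casarotti \cite{BC}.

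%=====================================================================
\section{Transversal relations}\label{sec:rel}
%=====================================================================

For a finite set $A\subset\ZZ^d$ let $V(A)$ be the real span of the monomials $x^\alpha$, $\alpha\in A$, regarded as functions on $(\RR\setminus\{0\})^d$. This section reduces the construction of transversal relations for $V(A)$ to the case of a box. The definitions follow the statement.

\begin{theorem}[Gluing]\label{th:glue}
Let $s_1,\dots,s_d$ be odd positive integers and $Q=\{\alpha\in\ZZ^d:0\le\alpha_j<s_j\text{ for all }j\}$. Tile $\ZZ^d$ by the translates of $Q$ under $s_1\ZZ\times\dots\times s_d\ZZ$. Assume that $V(Q)$ has a transversal relation of length $k_0$. If a nonempty finite set $A\subset\ZZ^d$ meets exactly $m$ tiles, then $V(A)$ has a transversal relation of length $mk_0$.
\end{theorem}

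\subsection{Definition and first properties}

Let $V$ be a finite-dimensional $\KK$-vector space of smooth ($\KK=\RR$) or holomorphic ($\KK=\CC$) functions on a manifold $U$. Write $\ev_x\in V^*$ for evaluation at $x$, and consider
\[
\Phi_V\colon F(U,k)\times(\KK\setminus\{0\})^k\longrightarrow V^*,\qquad (x,a)\longmapsto\sum_{i=1}^k a_i\ev_{x_i}.
\]

\begin{definition}
A \emph{relation of length $k$} for $V$ is a zero $(x,a)$ of $\Phi_V$. The $x_i$ are its \emph{points} and the $a_i$ its \emph{weights}. The relation is \emph{transversal} if the differential of $\Phi_V$ at $(x,a)$ is surjective.
\end{definition}

If the components of $f$ span $V$, then $f$ is $k$-regular if and only if $V$ has no relation of length at most $k$.

\begin{lemma}\label{lem:basic}
Let $(x,a)$ be a relation for $V$.
\begin{compactenum}[\rm (i)]
\item It is transversal if and only if $v=0$ is the only $v\in V$ with $v(x_i)=0$ and $dv(x_i)=0$ for all $i$.
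\item If it is transversal, then it is a transversal relation for every subspace of $V$.
\item If it is transversal and the function $u$ vanishes nowhere, then the same points with the weights $a_i/u(x_i)$ form a transversal relation for $uV$.
\item If it is transversal and $V$ is a space of real polynomials on $\RR^d$, then it is a transversal relation for the space $V\otimes\CC$ of polynomials on $\CC^d$.
\end{compactenum}
\end{lemma}

\begin{proof}
The image of the differential is spanned by the functionals $v\mapsto v(x_i)$ and $v\mapsto a_i\,\partial_jv(x_i)$. Since all $a_i\neq0$, this gives (i). Parts (ii) and (iii) follow from (i). So does (iv), by taking real and imaginary parts of the coefficients of $v$.
\end{proof}

Transversal relations survive perturbations, by the following standard form of the implicit function theorem.

\begin{lemma}\label{lem:ift}
Let $\Omega\subset\RR^n$ be open, and let $\Psi_\tau\colon\Omega\to\RR^m$ be smooth maps that converge to $\Psi$ as $\tau\to\infty$, in the $C^1$-norm on compact sets. Suppose that $\Psi(z)=0$ and that $d\Psi(z)$ is surjective. Then for large $\tau$ there are points $z_\tau\to z$ such that $\Psi_\tau(z_\tau)=0$ and $d\Psi_\tau(z_\tau)$ is surjective.
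\end{lemma}

\subsection{Proof of Theorem~\ref{th:glue}}

Let $Q_1,\dots,Q_m$ be the tiles that meet $A$, and $c_1,\dots,c_m\in\ZZ^d$ their centers. The space $V(Q_\mu)$ is a monomial multiple of $V(Q)$. By Lemma~\ref{lem:basic}(ii) and (iii), each $V(A\cap Q_\mu)$ therefore has a transversal relation $(x^\mu,a^\mu)$ of length $k_0$. Put
\[
\ell_\mu(\alpha):=2\langle\alpha,c_\mu\rangle-|c_\mu|^2=|\alpha|^2-|\alpha-c_\mu|^2 .
\]
A lattice point of $Q_\nu$ is strictly closer to $c_\nu$ than to the center of any other tile. Hence
\begin{equation}\label{eq:nearest}
\ell_\mu(\alpha)<\ell_\nu(\alpha)\qquad\text{for }\alpha\in Q_\nu\text{ and }\mu\ne\nu .
\end{equation}

Let $(y^\mu,b^\mu)$ vary in a small neighborhood of $(x^\mu,a^\mu)$, for $\mu=1,\dots,m$. For $\tau>1$ consider the $mk_0$ points and weights
\begin{equation}\label{eq:scaled}
\big(\tau^{2c_{\mu,1}}y^\mu_{i,1},\dots,\tau^{2c_{\mu,d}}y^\mu_{i,d}\big),\qquad \tau^{-|c_\mu|^2}b^\mu_i
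\qquad(1\le\mu\le m,\ 1\le i\le k_0).
\end{equation}
These points are pairwise distinct for large $\tau$, because the centers are distinct and the coordinates of the $y_i^\mu$ are bounded and bounded away from $0$. For $\alpha\in A\cap Q_\nu$, evaluate $\Phi_{V(A)}$ at \eqref{eq:scaled} on the monomial $x^\alpha$, and divide by $\tau^{\ell_\nu(\alpha)}$. The result is
\[
\Psi_{\tau,\alpha}(y,b)=\sum_{\mu=1}^m\tau^{\ell_\mu(\alpha)-\ell_\nu(\alpha)}\sum_{i=1}^{k_0}b_i^\mu\,(y_i^\mu)^\alpha .
\]
By \eqref{eq:nearest} only the term $\mu=\nu$ survives as $\tau\to\infty$. So $\Psi_\tau=(\Psi_{\tau,\alpha})_{\alpha\in A}$ converges in $C^1$ to the product of the maps $\Phi_{V(A\cap Q_\nu)}$. This product has a zero with surjective differential at $(x^\nu,a^\nu)_\nu$. By Lemma~\ref{lem:ift}, $\Psi_\tau$ has such a zero nearby when $\tau$ is large. Since $\Psi_\tau$ differs from $\Phi_{V(A)}$ only by invertible linear changes of coordinates in source and target, we obtain the required relation.\qed

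%=====================================================================
\section{Sums of generic translates}\label{sec:translates}
%=====================================================================

The next result is due to Blomenhofer \& Casarotti \cite{BC}. We include a proof in the form that we need.

\begin{theorem}\label{th:translates}
Let $G$ be a connected complex linear algebraic group, $W$ an irreducible rational representation of $G$, and $T\subset W$ a subspace of dimension $t\ge1$. If $s\ge \frac1t\dim W+t$, then
\[
g_1T+\dots+g_sT=W
\]
for all $(g_1,\dots,g_s)$ in a nonempty Zariski open subset of $G^s$.
\end{theorem}

\begin{proof}
For $g\in G^s$ put $U(g)=g_1T+\dots+g_sT$, and let $w_s$ be the maximum of $\dim U(g)$. Since $U(hg)=hU(g)$ for $h\in G$, the maximum of $\dim(U(g)+T)$ is $w_{s+1}$. Both maxima are attained on a nonempty open set $\Omega_s\subset G^s$. On it the space $K(g):=U(g)\cap T$ has dimension
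\[
c_s:=w_s+t-w_{s+1}.
\]
Appending an entry to $g$ can only enlarge $K(g)$, so $0=c_0\le c_1\le c_2\le\dots\le t$.

We claim that $c_s=c_{s+1}>0$ implies $w_s=\dim W$. Take a generic sequence $(g_1,\dots,g_{2s})$. Every window of $s$ consecutive entries lies in $\Omega_s$, and every window of $s+1$ consecutive entries lies in $\Omega_{s+1}$. Because $c_s=c_{s+1}$, the space $K$ is the same for all these windows. In particular $K(g_1,\dots,g_s)=K(g_{s+1},\dots,g_{2s})$. Fixing the second half of the sequence, we find a subspace $K_0\neq0$ and a nonempty open set $\Omega\subset G^s$ with $K_0\subset U(g)$ for all $g\in\Omega$.

Fix $g\in\Omega$. The $h\in G$ with $h^{-1}g\in\Omega$ form a dense subset, and for these $hK_0\subset U(g)$. This is a closed condition, so it holds for all $h\in G$. As $W$ is irreducible, $U(g)=W$, and the claim is proved.

Let $s_0=\lfloor\frac1t\dim W\rfloor$. Then $c_{s_0}\ge1$, since otherwise $w_{s_0+1}=(s_0+1)t>\dim W$. If $w_{s_0+t-1}<\dim W$, the claim gives $c_{s_0}<c_{s_0+1}<\dots<c_{s_0+t}$, which contradicts $c_{s_0+t}\le t$. Hence $w_s=\dim W$ for all $s\ge s_0+t-1$.
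\end{proof}

%=====================================================================
\section{Periodic relations on the torus}\label{sec:torus}
%=====================================================================

In this section we prove the following theorem, which is the source of the constant $\kappa(d)$.

\begin{theorem}\label{th:box}
Let $n,L\ge1$ be integers, and let $Q$ be the box of Theorem~\ref{th:glue} with
\[
s_1=\dots=s_{d-1}=2n-1,\qquad s_d=2Ln-1 .
\]
Then $V(Q)$ has a transversal relation of length $\rho\, n^d$, where $\rho:=\lceil 2^dL/\kappa(d)\rceil+d+1$.
\end{theorem}

The relation is a union of $\rho$ cosets of a finite subgroup of the torus $\TT=\{z\in\CC^d:|z_1|=\dots=|z_d|=1\}$. Its frequencies split into residue classes modulo $n$. Transversality concerns all classes, each of which has at most $2^dL$ frequencies. Being a relation concerns only the class of $0$, which has just $2L-1$. This leads to the two requirements
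\begin{equation}\label{eq:rho}
\rho\ge\frac{2^dL}{d+1}+d+1\qquad\text{and}\qquad\rho\ge2L,
\end{equation}
and both hold by the definition of $\kappa(d)$.

\subsection{Choice of the cosets and the weights}

Let $E$ be the complex span of the monomials $w^\gamma$ with $\gamma\in\{-1,0\}^{d-1}\times\{-L,\dots,L-1\}$.

\begin{lemma}\label{lem:motif}
There are points $w_1,\dots,w_\rho\in\TT$ and nonzero real numbers $a_1,\dots,a_\rho$ such that:
\begin{compactenum}[\rm (i)]
\item the last coordinates $w_{1,d},\dots,w_{\rho,d}$ are pairwise distinct;
\item no nonzero $g\in E$ vanishes together with its differential at all of $w_1,\dots,w_\rho$;
\item $\sum_{i}a_i\,w_{i,d}^{\,\ell}=0$ for all integers $\ell$ with $|\ell|\le L-1$.
\end{compactenum}
\end{lemma}

\begin{proof}
Up to a monomial factor, $E$ is the space of sections of the line bundle $\mathcal O(1,\dots,1,2L-1)$ on $(\CC\mathrm P^1)^d$. This is an irreducible representation of $\mathrm{SL}_2(\CC)^d$ of dimension $2^dL$. For $w\in(\CC\mathrm P^1)^d$ let $T_w\subset E^*$ be the annihilator of the sections that vanish at $w$ together with their differential. The line bundle is very ample, so $\dim T_w=d+1$. The group permutes the spaces $T_w$ transitively.

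By Theorem~\ref{th:translates} and \eqref{eq:rho} we have $T_{w_1}+\dots+T_{w_\rho}=E^*$ for generic $w_1,\dots,w_\rho$. So (i) and (ii) hold on a nonempty Zariski open set of tuples. This set meets $\TT^\rho$, which is Zariski dense.

The real trigonometric polynomials of degree at most $L-1$ in one variable form a space of dimension $2L-1$, and a nonzero one has at most $2L-2$ zeros on the circle. By (i), any $2L$ of the $\rho\ge 2L$ evaluations at the points $w_{i,d}$ therefore satisfy a real linear dependence in which all $2L$ coefficients are nonzero. A generic linear combination of these dependences gives (iii) with all $a_i\ne0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:box}}

Put $b_j=(s_j-1)/2$ and
\[
B=\{\alpha\in\ZZ^d:|\alpha_j|\le b_j\text{ for all }j\},\qquad\text{so that }\ b_1=\dots=b_{d-1}=n-1,\quad b_d=Ln-1 .
\]
Let $\mathcal T$ be the space of real-valued functions on $\TT$ of the form $\sum_{\alpha\in B}c_\alpha z^\alpha$. Write $z^n=(z_1^n,\dots,z_d^n)$ and $\Gamma=\{\zeta\in\TT:\zeta^n=1\}$. With the data of Lemma~\ref{lem:motif}, consider the $\Gamma$-invariant set
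\[
X=\{z\in\TT: z^n\in\{w_1,\dots,w_\rho\}\}
\]
of $\rho n^d$ points, and give $z\in X$ the weight $a_i$ if $z^n=w_i$.

\medskip\noindent\textbf{(1)} \emph{This is a relation for $\mathcal T$.}
The sum of $z^\alpha$ over all $z$ with $z^n=w_i$ equals $n^dw_i^\gamma$ if $\alpha=n\gamma$ with $\gamma\in\ZZ^d$, and it is zero if $\alpha\notin n\ZZ^d$. If $n\gamma\in B$, then $\gamma=(0,\dots,0,\ell)$ with $|\ell|\le L-1$. So the assertion follows from Lemma~\ref{lem:motif}(iii).

\medskip\noindent\textbf{(2)} \emph{The relation is transversal.}
Suppose that $v\in\mathcal T$ and $dv$ vanish on $X$. Every $\alpha\in B$ can be written uniquely as $\beta+n\gamma$ with $\beta\in\{0,\dots,n-1\}^d$, and then $\gamma\in\{-1,0\}^{d-1}\times\{-L,\dots,L-1\}$. Hence
\[
v(z)=\sum_\beta z^\beta g_\beta(z^n)\quad\text{with }g_\beta\in E,\qquad\text{where}\quad
z^\beta g_\beta(z^n)=n^{-d}\sum_{\zeta\in\Gamma}\zeta^{-\beta}v(\zeta z).
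\]
Since $X$ is $\Gamma$-invariant, each summand $z^\beta g_\beta(z^n)$ vanishes on $X$ together with its differential. The map $z\mapsto z^n$ is a local diffeomorphism of $\TT$, so $g_\beta|_\TT$ and its differential vanish at $w_1,\dots,w_\rho$. The tangent spaces of $\TT$ span $\CC^d$ over $\CC$, so the complex differential of $g_\beta$ vanishes there too. By Lemma~\ref{lem:motif}(ii) all $g_\beta$ are zero. Thus $v=0$, and Lemma~\ref{lem:basic}(i) applies.

\medskip\noindent\textbf{(3)} \emph{Passage to monomials.}
The space $\mathcal T$ is invariant under translations of $\TT$. So we may translate $X$ and assume that no coordinate of a point of $X$ equals $\pm1$. The substitution $z_j=(1+ix_j)/(1-ix_j)$ is a diffeomorphism from $(\RR\setminus\{0\})^d$ onto the part of $\TT$ where no coordinate equals $\pm1$. Under it
\[
z_j^{\alpha_j}=(1+x_j^2)^{-b_j}(1+ix_j)^{b_j+\alpha_j}(1-ix_j)^{b_j-\alpha_j}.
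\]
Comparing dimensions, we see that it carries $\mathcal T$ onto $\prod_j(1+x_j^2)^{-b_j}\cdot V(Q)$. Lemma~\ref{lem:basic}(iii) completes the proof.\qed

%=====================================================================
\section{Transversal relations for polynomials}\label{sec:poly}
%=====================================================================

Let $P_e(\KK^d)$ be the space of polynomials of degree at most $e$ on $\KK^d$. We denote by $r(d,e)$ the least length of a transversal relation for $P_e(\RR^d)$. Counting dimensions gives $r(d,e)\ge\frac1{d+1}\binom{e+d}d$. For $d\ge3$ this trivial bound is asymptotically attained.

\begin{theorem}\label{th:poly}
For every $d\ge1$ there is a constant $C'_d$ such that for all $e\ge1$
\[
r(d,e)\ \le\ \frac{e^d}{d!\,\kappa(d)}+C_d'\,e^{d-\frac13}.
\]
\end{theorem}

\begin{proof}
We have $P_e(\RR^d)=V(A)$ for $A=\{\alpha\in\ZZ^d_{\ge0}:\alpha_1+\dots+\alpha_d\le e\}$. Use the box of Theorem~\ref{th:box} with $n=L=\lceil e^{1/3}\rceil$, and put $\sigma=s_1+\dots+s_d$.

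If a tile meets $A$, then its lowest corner $q$ lies in $A$. The real boxes $q+\prod_j[0,s_j)$ of these tiles are disjoint, and they lie in the simplex $\{y\in\RR^d_{\ge0}:\sum_j y_j\le e+\sigma\}$. So at most $(e+\sigma)^d/(d!\,s_1\cdots s_d)$ tiles meet $A$. Theorems~\ref{th:glue} and~\ref{th:box} give
\[
r(d,e)\le\frac{(e+\sigma)^d}{d!}\cdot\frac{\rho\,n^d}{s_1\cdots s_d}.
\]
With constants depending only on $d$,
\[
\sigma=O(e^{2/3}),\qquad s_1\cdots s_d=2^dLn^d\big(1+O(e^{-1/3})\big),\qquad \rho=\frac{2^dL}{\kappa(d)}\big(1+O(e^{-1/3})\big).
\]
The theorem follows.
\end{proof}

%=====================================================================
\section{Stably $k$-regular maps}\label{sec:stable}
%=====================================================================

We now prove Theorem~\ref{th:main}. The lower bound comes from the following statement about individual maps.

\begin{theorem}\label{th:osc}
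Let $f$ be a smooth ($\KK=\RR$) or holomorphic ($\KK=\CC$) map from a neighborhood of $p\in\KK^d$ to $\KK^N$. Suppose that the Taylor polynomials of degree $e$ at $p$ of the $N$ components of $f$ are linearly independent. If $k\ge r(d,e)$, then $f$ is not $k$-regular on any neighborhood of $p$.
\end{theorem}

\begin{proof}
We may assume $p=0$. Let $V$ be the span of the components of $f$. By assumption, the Taylor series of every nonzero $v\in V$ has a nonzero term of degree at most $e$. Choose a basis $v_1,\dots,v_N$ of $V$ adapted to the filtration by order of vanishing at $0$. Then the lowest-order homogeneous Taylor terms $q_1,\dots,q_N$ are linearly independent, of degrees $m_j\le e$. As $\tau\to\infty$,
\[
\tau^{m_j}v_j(x/\tau)\longrightarrow q_j(x)\qquad\text{in $C^1$ on compact sets.}
\]
Let $(x,a)$ be a transversal relation of length $r(d,e)$ for $P_e(\RR^d)$. By Lemma~\ref{lem:basic}(iv) and (ii) it is a transversal relation for the $\KK$-span of $q_1,\dots,q_N$. Lemma~\ref{lem:ift} gives, for all large $\tau$, points and weights $(y,b)$ near $(x,a)$ with $\sum_ib_iv_j(y_i/\tau)=0$ for every $j$. Hence the vectors $f(y_i/\tau)$ are linearly dependent. The points $y_i/\tau$ are distinct and tend to $0$.
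\end{proof}

\subsection{The upper bound}

Let $H_{d,k}$ be the set of ideals of colength $k$ in $\CC[x_1,\dots,x_d]$ that are supported at the origin and are limits, in the Hilbert scheme, of ideals of $k$ distinct points. It is a projective variety, since the Hilbert--Chow morphism is projective. The following is the construction of \cite{BJJM}, supplemented by a proof of stability.

\begin{proposition}\label{prop:upper}
For $\KK=\RR$ and $\KK=\CC$ we have $\Nst_\KK(d,k)\le k+\dim H_{d,k}$.
\end{proposition}

\begin{proof}
Put $N=k+\dim H_{d,k}$ and $P=P_{k-1}(\CC^d)$, and fix a norm on $P^*$. For every ideal $I$ of colength $k$ the map $P\to\CC[x]/I$ is onto. So the annihilators $(I\cap P)^\perp\subset P^*$ form a vector bundle of rank $k$ over the Hilbert scheme. Their union $Z$ over $I\in H_{d,k}$ is a closed algebraic cone of dimension at most $N$. The linear maps $P^*\to\CC^N$ whose kernel meets $Z$ only in $0$ form a nonempty Zariski open set, so one of them is defined over $\RR$. It has the form $\mu\mapsto\mu(f)$ for a polynomial map $f$ with real coefficients.

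We claim that there are $c,\varepsilon>0$ such that
\begin{equation}\label{eq:below}
|\mu(f)|\ge c\,\|\mu\|\qquad\text{for all }\mu=\textstyle\sum_{i=1}^k a_i\ev_{x_i}\in P^*\text{ with distinct }x_i\text{ and }|x_i|\le\varepsilon .
\end{equation}
Otherwise there are such functionals $\mu_n$ of norm $1$, with points tending to $0$ and with $\mu_n(f)\to0$. After passing to a subsequence, the ideals of the point sets converge to some $I\in H_{d,k}$, and the $\mu_n$ converge to some $\mu\in(I\cap P)^\perp\subset Z$. Then $\|\mu\|=1$ and $\mu(f)=0$, a contradiction.

Now let $h$ be admissible on $\varepsilon D$, and let $x_1,\dots,x_k\in\varepsilon D$ be distinct. The Kergin interpolant \cite{Kergin,MM}
\[
\hat h(x)=\sum_{j=0}^{k-1}\int_{\Delta^j}d^jh(t_1x_1+\dots+t_{j+1}x_{j+1})(x-x_1,\dots,x-x_j)\,dt,
\]
where the simplex $\Delta^j$ has total mass $1/j!$, is a polynomial over $\KK$ of degree at most $k-1$ that agrees with $h$ at $x_1,\dots,x_k$. Its coefficients are bounded by a constant times $\|h\|_{C^{k-1}}$, uniformly in the points. Therefore
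\begin{equation}\label{eq:kergin}
\Big|\sum_ia_ih(x_i)\Big|=|\mu(\hat h)|\le C\,\|h\|_{C^{k-1}}\,\|\mu\| .
\end{equation}
If $a\ne0$, then $\mu\neq0$, because $P$ interpolates at any $k$ points. By \eqref{eq:below} and \eqref{eq:kergin}, the map $f+h$ is $k$-regular on $\varepsilon D$ whenever $C\|h\|_{C^{k-1}}<c$. It remains to rescale the ball.
\end{proof}

The set $H_{1,k}$ is a point, and $\dim H_{2,k}\le k-1$ by Brian\c con's theorem \cite{Briancon}. In general $H_{d,k}$ lies in the closure of the $dk$-dimensional variety of sets of $k$ points, so $\dim H_{d,k}\le dk$. In all cases $\Nst_\KK(d,k)\le\kappa(d)k$.

\subsection{The lower bound}

Let $N=\Nst_\KK(d,k)$, and let $f\colon D\to\KK^N$ be stably $k$-regular. Let $e$ be the least positive integer with $\binom{e+d}d\ge N$. Since $\binom{e-1+d}{d}\ge e^d/d!$, minimality gives $e^d\le d!\,N$.

Choose a map $g\colon\KK^d\to\KK^N$ whose components are linearly independent elements of $P_e(\KK^d)$. For all but finitely many $t\in\RR$, the Taylor polynomials of degree $e$ at $0$ of the components of $f+tg$ are linearly independent. Indeed, a maximal minor of their coefficient matrix is a polynomial in $t$ with nonzero leading coefficient. For small $t$ the map $f+tg$ is $k$-regular, by stability. Theorems~\ref{th:osc} and~\ref{th:poly} now give
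\[
k<r(d,e)\le\frac{N}{\kappa(d)}+C'_d\,(d!\,N)^{1-\frac1{3d}}.
\]
In the last term we use $N\le\kappa(d)k$ and obtain $N\ge\kappa(d)k-C_dk^{1-1/(3d)}$. This completes the proof of Theorem~\ref{th:main}.\qed

\begin{remark}\label{rem:bounded}
Say that an admissible map $f$ has \emph{bounded interpolation} if there are $C$ and $r$ such that every admissible function $h$ agrees at any $k$ nodes with some $\sum_j\lambda_jf_j$, where $|\lambda|\le C\|h\|_{C^r}$. Then $f$ is $k$-regular and
\[
\Big|\sum_ia_ih(x_i)\Big|\le C\,\|h\|_{C^r}\,\Big|\sum_ia_if(x_i)\Big| ,
\]
so $f$ is stably $k$-regular. Conversely, an inequality of this form yields bounded interpolation: extend the functional $\sum_i a_if(x_i)\mapsto\sum_i a_ih(x_i)$ to $\KK^N$ without increasing its norm. By \eqref{eq:below} and \eqref{eq:kergin} this applies to the maps of Proposition~\ref{prop:upper}. Hence the estimates of Theorem~\ref{th:main} also hold for the least dimension of a space of functions with bounded interpolation at $k$ nodes.
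\end{remark}

%=====================================================================
\section{Equivariant maps and regularity at finite resolution}\label{sec:sep}
%=====================================================================

Call $(x_1,\dots,x_k)$ \emph{$\delta$-separated} if $|x_i-x_j|\ge\delta$ for $i\ne j$. Recall that $\Nsep(d,k)$ is the least $N$ such that, for every $\delta>0$, some continuous map $[0,1]^d\to\RR^N$ sends all $\delta$-separated $k$-tuples to linearly independent vectors. The next theorem shows that the extra $k$ dimensions in Theorem~\ref{th:main} are invisible on every compact part of the configuration space.

\begin{theorem}\label{th:sep}
For all $d,k\ge1$ we have $\Nsep(d,k)\le dk$. If $d$ is a power of $2$, then $\Nsep(d,k)\ge dk-(d-1)\alpha(k)$.
\end{theorem}

We use the cell complex of Blagojevi\'c \& Ziegler \cite{BZ}. This is a finite free $\Sym_k$-complex $\mathcal F(d,k)$ of dimension $(d-1)(k-1)$, which is an equivariant deformation retract of $F(\RR^d,k)$. The construction in the first half of the proof is modelled on the coverings in the superposition theorem of Kolmogorov and Ostrand \cite{Ostrand}.

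\begin{proof}
Triangulate $[0,1]^{d-1}$ by simplices of diameter less than $\delta/2$, and let $\lambda_1,\dots,\lambda_m$ be the barycentric coordinate functions of the vertices. Put $\gamma(s)=(1,s,\dots,s^{dk-1})$, and define
\[
f(y,t)=\sum_{j=1}^m\lambda_j(y)\,\gamma(2j+t)\qquad\text{for }(y,t)\in[0,1]^{d-1}\times[0,1].
\]
Let $(y_1,t_1),\dots,(y_k,t_k)$ be $\delta$-separated, and suppose that $\sum_ia_if(y_i,t_i)=0$. There are at most $dk$ pairs $(i,j)$ with $\lambda_j(y_i)\ne0$. For these pairs the numbers $2j+t_i$ are distinct. Indeed, $2j+t_i=2j'+t_{i'}$ forces $j=j'$ and $t_i=t_{i'}$. Then $y_i$ and $y_{i'}$ lie in the star of one vertex, so $|y_i-y_{i'}|<\delta$ and $i=i'$. By the Vandermonde determinant, $a_i\lambda_j(y_i)=0$ for all $i$ and $j$. Summing over $j$ gives $a_i=0$.

For the lower bound, note that $\mathcal F(d,k)$ is compact. After scaling and translation it consists of $\delta$-separated tuples in $[0,1]^d$, for some $\delta>0$. So an equivariant map \eqref{eq:test} exists for $N=\Nsep(d,k)$, and \eqref{eq:chisholm} applies.
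\end{proof}

\begin{corollary}\label{cor:gap}
Let $d\ge3$ and
\[
d(k-1)+1\ \le\ N\ <\ (d+1)k-C_d\,k^{1-\frac1{3d}}.
\]
Then there is an $\Sym_k$-equivariant map $F(\RR^d,k)\to V_k(\RR^N)$, but there is no stably $k$-regular map from the $d$-ball to $\RR^N$.
\end{corollary}

\begin{proof}
The Stiefel manifold is $(N-k-1)$-connected, and $N-k\ge(d-1)(k-1)=\dim\mathcal F(d,k)$. So an equivariant map can be built cell by cell. The second statement is Theorem~\ref{th:main}.
\end{proof}

\begin{remark}
A $k$-regular map $\CC^2\to\CC^{2k-1}$, as constructed in \cite{BJJM}, is in particular a $k$-regular map $\RR^4\to\RR^{4k-2}$. With \eqref{eq:chisholm} this gives $N(4,k)=4k-O(\log k)$, whereas $\Nst_\RR(4,k)=5k-o(k)$. For large $k$ these maps are thus stable under holomorphic perturbations, but not under smooth ones.
\end{remark}

%=====================================================================
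\section{Some applications}\label{sec:app}
%=====================================================================

\subsection{The conjecture of Buczy\'nski, Januszkiewicz, Jelisiejew \& Micha{\l}ek}

\begin{conjecture}[\cite{BJJM}]
A continuous $k$-regular map $\CC^d\to\CC^N$ exists if and only if $N\ge d(k-1)+1$.
\end{conjecture}

The conjecture was motivated by the bound $N\le k+\dim H_{d,k}$ and its refinements. That bound equals $d(k-1)+1$ when $H_{d,k}$ has the dimension $(d-1)(k-1)$ of its curvilinear part.

\begin{corollary}
Let $d\ge3$. For all large $k$ there is no stably $k$-regular holomorphic map from the ball in $\CC^d$ to $\CC^{d(k-1)+1}$. Moreover,
\[
dk-C_d\,k^{1-\frac1{3d}}\ \le\ \dim H_{d,k}\ \le\ dk .
\]
\end{corollary}

\begin{proof}
Combine Theorem~\ref{th:main} and Proposition~\ref{prop:upper}.
\end{proof}

The conjecture as stated, for continuous maps, remains open. For $d\ge3$ and large $k$, a holomorphic map that attains the conjectured value would have to violate the hypothesis of Theorem~\ref{th:osc} at every point, for each $e$ with $r(d,e)\le k$.

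\subsection{Compact manifolds}

\begin{corollary}
Let $M$ be a nonempty compact smooth manifold of dimension $d\ge3$, possibly with boundary. Let $N$ be minimal such that the $k$-regular maps contain a nonempty open subset of $C^\infty(M,\RR^N)$. Then
\[
(d+1)k-C_d\,k^{1-\frac1{3d}}\le N\le(d+1)k .
\]
\end{corollary}

\begin{proof}
The proof of the lower bound in Theorem~\ref{th:main} takes place in a coordinate ball, and its perturbation $g$ extends smoothly to $M$.

For the upper bound, embed $M$ in a closed $d$-manifold. By the Nash--Tognoli theorem \cite{Tognoli}, the latter is diffeomorphic to a nonsingular real algebraic set $Y$ in the interior of a ball in some $\RR^n$. The Zariski closure $Z\subset P_{k-1}(\CC^n)^*$ of the set of functionals $\sum_{i=1}^ka_i\ev_{x_i}$ with $x_i\in Y$ is a cone of dimension at most $(d+1)k$. As in Proposition~\ref{prop:upper}, there is a real polynomial map $f$ with $(d+1)k$ components such that $|\mu(f)|\ge c\|\mu\|$ on $Z$. Smooth maps on $M$ extend to the ball with $C^{k-1}$-norm enlarged by at most a constant factor. So \eqref{eq:kergin} shows that all maps close to $f|_M$ are $k$-regular.
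\end{proof}

\subsection{The maximal Waring rank}

The \emph{Waring rank} over $\KK$ of a form of degree $e$ is the least number of $e$-th powers of linear forms over $\KK$ of which it is a linear combination. Let $R_\KK(d,e)$ be its maximum over all forms of degree $e$ in $d+1$ variables.

\begin{theorem}
For fixed $d\ge1$, and for $\KK=\RR$ and $\KK=\CC$,
\[
R_\KK(d,e)=\big(1+O(e^{-1/3})\big)\,\frac1{\kappa(d)}\binom{e+d}{d}.
\]
In particular, in four or more variables the maximal rank, real or complex, is asymptotic to the generic complex rank.
\end{theorem}

\begin{proof}
Let $V=P_e(\KK^d)$ and $k=r(d,e)$. The map $\Phi_V$ is a submersion at one of its zeros, so its image contains a neighborhood of $0\in V^*$. It is also linear in the weights, and hence surjective. There is an isomorphism from $V^*$ to the space of forms of degree $e$ in $X_0,\dots,X_d$ that sends $\ev_x$ to $(X_0+x_1X_1+\dots+x_dX_d)^e$. Thus $R_\KK(d,e)\le r(d,e)$, and Theorem~\ref{th:poly} gives the upper bound.

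By counting dimensions, both $R_\KK(d,e)$ and the generic complex rank are at least $\frac1{d+1}\binom{e+d}d$. This is the lower bound for $d\ge3$. For $d\le2$ we use monomials. If $1\le a_0\le\dots\le a_d$, then $X_0^{a_0}\cdots X_d^{a_d}$ has complex rank $\prod_{j\ge1}(a_j+1)$ by \cite{CCG}. Taking $a_0=1$ and the other exponents as equal as possible gives rank $e$ for $d=1$, and rank at least $e^2/4$ for $d=2$.
\end{proof}

\begin{remark}
The space $P_e(\RR^d)$ is invariant under affine maps, so the relation can be moved into any nonempty open set. The same proof therefore shows that every linear functional on $P_e(\RR^d)$ has a cubature formula with $r(d,e)$ nodes in that set, where weights of both signs are allowed.
\end{remark}

\subsection{The maximal rank of tensors}

The same principle applies to the Segre embedding.

\begin{theorem}
For $\KK=\RR$ and $\KK=\CC$, the maximal rank of a tensor in $\KK^n\otimes\KK^n\otimes\KK^n$ is $\frac13n^2+O(n^{9/5})$.
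\end{theorem}

\begin{proof}
Consider the maps
\[
\Sigma_r\colon(\KK^n\times\KK^n\times\KK^n)^r\longrightarrow\KK^n\otimes\KK^n\otimes\KK^n,\qquad (u_i,v_i,w_i)_i\longmapsto\textstyle\sum_iu_i\otimes v_i\otimes w_i .
\]
The maximal rank is the least $r$ for which $\Sigma_r$ is onto. Comparing dimensions gives $r\ge n^2/3$. Since $\Sigma_r$ is homogeneous, it is onto as soon as it is a submersion at one of its zeros. We construct a real zero of this kind.

Let $n\ge2$ and $m=\lfloor n^{1/5}\rfloor$, and let $e_0,\dots,e_{n-1}$ be the standard basis. Choose $2m-1$ distinct real numbers $z_j$, with Lagrange polynomials $\sum_{c=0}^{2m-2}\ell_{jc}z^c$. Interpolating $z^{a+b}$ gives
\[
\sum_{a,b=0}^{m-1}e_a\otimes e_b\otimes e_{a+b}-\sum_{j=1}^{2m-1}\Big(\sum_{a=0}^{m-1}z_j^ae_a\Big)\otimes\Big(\sum_{b=0}^{m-1}z_j^be_b\Big)\otimes\Big(\sum_{c=0}^{2m-2}\ell_{jc}e_c\Big)=0 .
\]
This is a zero of $\Sigma_{r_0}$ for $r_0=m^2+2m-1$. Varying one factor in a term of the first sum, we see that the image of the differential at this zero contains the tensors
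\[
e_c\otimes e_b\otimes e_{a+b},\qquad e_a\otimes e_c\otimes e_{a+b},\qquad e_a\otimes e_b\otimes e_c
\]
for $0\le a,b<m$ and $2m-1\le c<n$. These are distinct basis tensors, so they span a space $T$ of dimension $t=3m^2(n-2m+1)$.

Apply Theorem~\ref{th:translates} to the group $\mathrm{GL}_n(\CC)^3$, whose real points are Zariski dense. For $s=\lceil n^3/t\rceil+t$ we find real $g_1,\dots,g_s$ such that $g_1T+\dots+g_sT$ is the whole tensor space. The translates of the above zero by $g_1,\dots,g_s$ together form a zero of $\Sigma_{sr_0}$ with surjective differential. Hence the maximal rank is at most
\[
sr_0\le(m^2+2m)\Big(\frac{n^3}{3m^2(n-2m+1)}+3m^2n+1\Big)=\frac{n^2}3+O\Big(\frac{n^2}{m}+m^4n\Big)=\frac{n^2}3+O(n^{9/5}).\qedhere
\]
\end{proof}

\end{document}
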